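\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{terminology}[theorem]{Terminology}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}

\title{The Growth of Thompson's Group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the growth of Thompson's group $F$ with respect to the generating set $\{x_0,x_1\}$. The number of elements of length $n$ is asymptotic to a constant multiple of $\bigl((3+\sqrt5)/2\bigr)^n$. This proves a conjecture of Elder, Fusy and Rechnitzer on the growth rate.

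We then show that the growth series of $F$ is not rational, answering a question from Belk's thesis. In fact it is not algebraic, and it satisfies no linear differential equation with polynomial coefficients. Both proofs start from the Belk--Brown length formula for forest diagrams.
\end{abstract}

Let $S_n$ be the number of elements of $F$ of length $n$ with respect to $\{x_0,x_1\}$, and let:
\[
S(x)=\sum_{n=0}^\infty S_nx^n=1+4x+12x^2+36x^3+108x^4+314x^5+\cdots
\]
A power series is \emph{D-finite} if it satisfies a nontrivial linear differential equation with polynomial coefficients. Every rational or algebraic series is D-finite. In this paper we prove the following two theorems.

\begin{main}\label{A}
There is a constant $C>0$ such that:
\[
S_n=C\left(\frac{3+\sqrt5}{2}\right)^{n}+O\bigl((5/2)^n\bigr)
\]
In particular, the growth rate of $F$ is exactly $(3+\sqrt5)/2$.
\end{main}

\begin{main}\label{B}
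The growth series $S(x)$ is not D-finite.
\end{main}

The first length formula for $F$ is due to S.~B.~Fordham \cite{Ford}. J.~Belk and K.~Brown \cite{Belk,BeBr} simplified it using forest diagrams, and used their version to count the \emph{positive} elements of each length \cite[theorem 5.2.1]{Belk}. That count was also obtained by J.~Burillo \cite{Bur}. It gives a rational series with growth rate $2.2469\ldots$

For the whole group, V.~Guba \cite{Guba} proved that the growth rate is at least $(3+\sqrt5)/2=2.61803\ldots$, and we will use this bound. M.~Elder, \'E.~Fusy and A.~Rechnitzer \cite{EFR} computed $S_n$ for $n\le1500$, deduced the upper bound $2.62167\ldots$, and conjectured that Guba's bound is sharp. They also found no low-order equation for $S(x)$ in their data. Whether the growth series is rational is question 1.5.11 of \cite{Belk}, and F.~Matucci \cite[question 8.6.1]{Mat} asks also whether it is algebraic.

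In sections 1 and 2 we turn the length formula into a problem about weighted paths. The idea of reading a forest diagram one column at a time comes from \cite{EFR}, though our encoding is different. In sections 3 and 4 we put the transfer operator into triangular form and apply the kernel method (see \cite{BMM}), and we prove theorem \ref{A} in section 5.

Sections 6 through 8 contain the proof of theorem \ref{B}. There we lift our equations to the universal cover of an elliptic curve and follow poles along the orbits of a translation. These techniques come from the theory of walks in the quarter plane \cite{FIM,KuRa,DHRS}. We combine them with a monodromy argument in the length variable.

\section{The Length Formula}

Each element of $F$ has a unique \emph{reduced forest diagram} \cite[chapter 3]{Belk}. This consists of two bi-infinite binary forests, each with finitely many carets and a pointer at one tree, whose leaves are matched in order. ``Reduced'' means that there is no \emph{opposing pair} of carets: no two adjacent leaves are siblings in both forests. The \emph{support} is the smallest interval of leaves containing the two pointed trees and all carets.

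A space between adjacent leaves of a forest is \emph{interior} if the leaves belong to the same tree, and \emph{exterior} otherwise. Interior spaces are in bijection with carets. Give each space the first of the following labels that applies:
\begin{enumerate}
\item[$\mathbf L$:] it is exterior and to the left of the pointer;
\item[$\mathbf N$:] the leaf on its right is the left child of a caret;
\item[$\mathbf R$:] it is exterior;
\item[$\mathbf I$:] it is interior.
\end{enumerate}
The \emph{weight} of a space in a diagram is determined by its two labels:
\[
\begin{array}{c|cccc}
 &\mathbf L&\mathbf N&\mathbf R&\mathbf I\\\hline
\mathbf L&2&1&1&1\\
\mathbf N&1&2&2&2\\
\mathbf R&1&2&2&0\\
\mathbf I&1&2&0&0
\end{array}
\]

\begin{theorem}[{Belk and Brown; \cite[theorem 4.2.2]{Belk}}]
The length of an element of $F$ is the number of carets in its reduced forest diagram plus the total weight of the spaces in the support.
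\end{theorem}

\begin{notation}
Throughout the paper:
\[
t=x^2,\qquad s=1-t,\qquad c=st,\qquad \nu=\frac1{1-x},\qquad x_*=\frac{3-\sqrt5}{2}
\]
\end{notation}

It is easier to count diagrams if we allow some padding around the support.

\begin{definition}
A \emph{frame} is a pair of finite pointed forests with the same number $m\ge1$ of leaves. Number the leaves $1,\ldots,m$ and the spaces $0,\ldots,m$, so that leaf $j$ lies between spaces $j-1$ and $j$. The \emph{cost} of a frame is its number of carets plus the total weight of spaces $0,\ldots,m-1$.
\end{definition}

\begin{proposition}\label{frames}
Let $W$ be the sum of $x^{\mathrm{cost}}$ over all reduced frames. Then $W=tS/s^2$.
\end{proposition}
\begin{proof}
A reduced frame is the support of a reduced diagram, together with $i\ge0$ trivial columns on the left and $j\ge0$ on the right. The padding contributes $i+1$ spaces labeled $(\mathbf L,\mathbf L)$ and $j$ labeled $(\mathbf R,\mathbf R)$, each of weight $2$.
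\end{proof}

\section{The Transfer Operator}

Given a finite forest, let $a_j$ be the number of carets whose leftmost leaf is $j$, and let $h_j$ be the number of carets having leaf $j$ in their left subtree. Then:
\[
h_0=h_m=0\qquad\text{and}\qquad h_{j+1}=\max(h_j-1,0)+a_{j+1}
\]
Every solution of these equations in nonnegative integers comes from exactly one forest. (Writing $a_j$ caret symbols before the $j$th leaf gives the forest in prefix notation, and $h_j$ counts the right subtrees still to be supplied.) Space $j$ is exterior if and only if $h_j=0$, and leaf $j+1$ is a left child if and only if $a_{j+1}>0$.

In a pointed forest, give space $j$ the \emph{state} $L_{h_j}$ if it is to the left of the pointed tree, and $R_{h_j}$ otherwise. A pointed forest is then a path from $L_0$ to $R_0$, whose steps are:
\[
L_0\to L_a\text{ or }R_a,\qquad R_0\to R_a,\qquad L_h\to L_{h-1+a},\qquad R_h\to R_{h-1+a}
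\]
Here $a\ge0$ and $h\ge1$.

\begin{example}
Take a trivial tree followed by the tree $((\cdot\,\cdot)\,\cdot)$, with the pointer on the second. Then $(a_j)=(0,2,0,0)$, and the path is $L_0,L_0,R_2,R_1,R_0$.
\end{example}

Thus a frame is a path of pairs of states, from $\pp=(L_0,L_0)$ to $\qq=(R_0,R_0)$. Call a step \emph{flat} if $a=0$ in both forests. The weight table says that a space has weight $2$ at $\pp$ or $\qq$, and weight $1$ if exactly one state is $L_0$. In all other cases, it has weight $0$ if the next step is flat and $2$ if not.

Define the \emph{value} of a step to be $x^i$, where $i$ is the number of its two starting states with $h\ge1$, times the following factor:
\[
\begin{cases}
st&\text{if it starts at $\pp$ or $\qq$}\\
sx&\text{if exactly one starting state is $L_0$}\\
s(1+t)&\text{in the remaining cases, if it is flat}\\
st&\text{in the remaining cases, if it is not flat}
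\end{cases}
\]
The value of a path is the product of the values of its steps.

\begin{proposition}\label{paths}
$W$ is the total value of all paths from $\pp$ to $\qq$. Moreover, the total values $W_L$ and $W_R$ of all paths from $\pp$ to $\pp$ and from $\qq$ to $\qq$ (including the empty path) are power series with nonnegative coefficients.
\end{proposition}
\begin{proof}
By inclusion-exclusion, $W$ counts all frames with a chosen set of opposing pairs, where each chosen pair contributes a sign $-1$. Deleting the chosen pairs leaves an arbitrary frame with an arbitrary set of chosen leaves.

Attaching an opposing pair to leaf $j+1$ adds two carets and a space of weight $0$. It also changes the weight $w_j$ of space $j$ to the weight $w_j^+$ it would have before a non-flat step. Nothing else changes, so space $j$ contributes the factor $x^{w_j}-tx^{w_j^+}$. These are the factors listed above, and the powers $x^i$ count the carets.

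The same argument shows that $W_L$ counts reduced pairs of unpointed forests by cost, with every space given an $L$ state. The case of $W_R$ is identical.
\end{proof}

Let $\mathcal A$ be the Banach algebra of power series $\sum U_hz^h$ with norm $\sum|U_h|(3/5)^h$. We write a linear combination $\sum U_hL_h+\sum H_hR_h$ of states as $(U,H)\in\mathcal A\oplus\mathcal A$. For pairs of states we use the $\ell^1$ tensor square, with variables $z$ and $w$. Let:
\[
A=\frac1{1-z},\qquad B=\frac1{1-w},\qquad DU=\frac{U-U(0)}{z},\qquad QH=xDH+H(0)
\]
and define bounded operators:
\begin{align*}
X(U,H)&=\bigl(xDU,\;QH\bigr)\\
Y(U,H)&=\bigl(A\,(tDU+U(0)),\;A\,(xQH+U(0))\bigr)\\
T&=s\,(X\otimes X+Y\otimes Y)
\end{align*}
The matrix entries of $T$ are the values of the steps, with two exceptions. The entries for steps starting at $\pp$ must be multiplied by $t$, and the entry for $\qq\to\qq$ must be decreased by $s$.

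We will see in the next section that $1-T$ is invertible for small $x\ne0$. Let $\Gamma_{LL}$ and $\Gamma_{LR}$ be the coefficients of $\pp$ and $\qq$ in $(1-T)^{-1}\pp$, and let $\Gamma_{RR}$ be the coefficient of $\qq$ in $(1-T)^{-1}\qq$.

\begin{proposition}\label{formula}
Let $\alpha=t+s\Gamma_{LL}$ and $\beta=1+s\Gamma_{RR}$. For small $x\neq0$:
\[
S=\frac{s^2\,\Gamma_{LR}}{\alpha\beta},\qquad \frac t\alpha=1-sW_L,\qquad \frac1\beta=1-sW_R
\]
\end{proposition}
\begin{proof}
Let $\widetilde T$ be the matrix of step values, which has norm $O(|x|)$. The vector $\mathbf v=(1-\widetilde T)^{-1}\pp$ has coefficients $W_L$ at $\pp$ and $W$ at $\qq$. Therefore $(1-T)\mathbf v=\pp-sW_LT\pp-sW\qq$, and so:
\[
\mathbf v=(1-sW_L)(1-T)^{-1}\pp+sW_L\,\pp-sW(1-T)^{-1}\qq
\]
The coefficient of $\pp$ gives $(1-sW_L)\alpha=t$, and the coefficient of $\qq$ gives $W\beta=(1-sW_L)\Gamma_{LR}$. Starting from $\qq$ instead gives $W_R\beta=\Gamma_{RR}$. Now apply proposition \ref{frames}.
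\end{proof}

\section{Triangular Form}

For $|x|\le2/5$, we replace $(U,H)$ by two series $g,k$ and two scalars $y,r$:
\[
g=U-sDU,\qquad y=U(0),\qquad r=H(x),\qquad k=\frac{H-H(x)}{z-x}
\]
This is a bounded change of coordinates, with inverse $U=(sy-zg)/(s-z)$ and $H=r+(z-x)k$.

\begin{lemma}\label{coords}
The coordinates of $X(U,H)$ and $Y(U,H)$ are as follows:
\[
\begin{array}{c|cccc}
 &g&y&r&k\\\hline
X&xDg&x\bigl(y-g(0)\bigr)/s&r&xDk\\
Y&tD(Ag)&\bigl(y-tg(0)\bigr)/s&\nu(xr+y)&tA\,Dk+\nu(xr+y)A
\end{array}
\]
\end{lemma}
\begin{proof}
The $y$ column follows from $U'(0)=(y-g(0))/s$. The last two columns follow from $QH=r+x(z-x)Dk$ and $A=\nu+\nu(z-x)A$. The top left entry is clear.

For the bottom left entry, let $U_1=A(tDU+y)$. Since $g=y+(z-s)DU$, we have $Ag=U_1-DU$. Applying $D$ to $(1-z)U_1=tDU+y$ gives $tD^2U=DU_1-U_1$. Hence $tD(Ag)=U_1-sDU_1$.
\end{proof}

Thus $X$ and $Y$ are triangular for the order $g<y<r<k$, and $T$ is triangular for the product order on the sixteen pairs. Define:
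\[
\sigma_y(z)=t(1+A),\qquad \sigma_r(z)=sx(1+t\nu A)=x+x^4+x^3(1+x)(A-1)
\]

\begin{proposition}\label{resolvent}
The operator $(1-T)^{-1}$ is holomorphic on a neighborhood of $0<|x|\le2/5$, except for a pole of order at most one at $x_*$. The functions $\Gamma_{LL}$ and $\Gamma_{RR}$ are holomorphic at $x_*$ as well.
\end{proposition}
\begin{proof}
We examine the diagonal blocks, using $\|D\|=5/3$ and $\|A-1\|=3/2$.

\emph{Two series coordinates.}\quad The block of $T$ is $c\,(D\otimes D+t\,D_1\otimes D_2)$, where each $D_i$ is one of the compositions $DA$, $AD$. Rewrite this as:
\[
t(1-t^2)\,D\otimes D+t^2s\,(D_1\otimes D_2-D\otimes D)
\]
Since $|t|\le0.16$, its norm is at most:
\[
\tfrac{25}9\bigl(0.16\cdot1.0256+0.0256\cdot1.16\cdot\tfrac{21}4\bigr)=\tfrac89
\]

\emph{One series coordinate.}\quad The block of $T$ is $g\mapsto D(\sigma g)$ or $k\mapsto\sigma Dk$, where $\sigma$ is $\sigma_y$ or $\sigma_r$. Both of these series have norm at most $0.56$, so the block has norm at most $14/15$.

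\emph{No series coordinates.}\quad The blocks of $1-T$ are the scalars:
\[
(y,y)\colon\ -2t/s,\qquad (r,r)\colon\ -2x^3\nu,\qquad (y,r)\text{ and }(r,y)\colon\ \nu\,(1-3x+x^2)
\]

Each block of $(1-T)^{-1}$ is a finite sum, over increasing chains of pairs, of products of inverted diagonal blocks and off-diagonal blocks. No chain contains both $(y,r)$ and $(r,y)$, so the pole is at most simple. The chains for $\Gamma_{LL}$ and $\Gamma_{RR}$ contain neither.
\end{proof}

\section{The Kernel Equations}

Next we write out the equation $\mathbf v=\pp+T\mathbf v$. Let:
\[
K(z,w)=zw-c\,(1+tAB),\qquad P(z)=-z^2+(1+t)z-2t,\qquad \kappa(z)=\frac{A}{z-x}
\]
Note that:
\[
K(s,w)=sB\,P(w),\qquad P(s)=-2t^2,\qquad P(x)=x(1-3x+x^2)
\]
and that $K(x,w)=x\bigl(w-\sigma_r(w)\bigr)$.

For $0<x\le2/5$, the smaller root of $P$ is:
\[
\xi=\tfrac12\bigl(1+t-\sqrt{1-6t+t^2}\bigr)\in(0,3/5)
\]
Let $\xi'$ be the smaller root of $w=\sigma_r(w)$. Since $\sigma_r>x$ on $[0,1)$ and $\sigma_r(5/9)\le0.5376$, we have $x<\xi'<5/9$.

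\begin{proposition}\label{kernel}
For $0<|x|\le2/5$ and $x\ne x_*$, there exist numbers $a,b,e$, functions $f,\Lambda,v$ holomorphic on $|z|<3/5$, and functions $u,E,\psi,\chi$ holomorphic there except for at most a simple pole at $z=x$, with the following properties.
\begin{enumerate}
\item They depend holomorphically on $x$ (after multiplication by $z-x$, for the last four).
\item $b=(2a-s^2)/2t$, $\ \alpha=t+b$, $\ \Gamma_{LR}=2\psi(0)$, $\ \Gamma_{RR}=2\chi(0)$, and $v(0)=0$.
\item $P\Lambda=t\,(sz-a-f)$ and $PE=xb\kappa+e-u$.
\item Whenever $K(z,w)=0$ and $|z|,|w|<3/5$:
\begin{align}
f(z)+f(w)&=zw\label{ef}\\
u(z)-v(w)&=x\kappa(z)\Lambda(w)\label{eu}\\
\psi(z)+\psi(w)&=t\bigl(x\kappa(w)E(z)+x\kappa(z)E(w)+b\kappa(z)\kappa(w)\bigr)\label{epsi}\\
\chi(z)+\chi(w)&=t/\bigl((z-x)(w-x)\bigr)\label{echi}
\end{align}
\end{enumerate}
The statements about $a$, $b$, $f$, $\Lambda$ and $\chi$ alone also hold at $x_*$.
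\end{proposition}
\begin{proof}
We use the coordinates $g,y,H$. The vector $(1-T)^{-1}\pp$ is symmetric, and we name its components as follows:
\[
\begin{array}{cccccc}
(g,g)&(y,g)&(y,y)&(H,g)&(H,y)&(H,H)\\\hline
G(z,w)&G_1(w)&G_0&M(z,w)&M_1(z)&V(z,w)
\end{array}
\]
Thus $G_0=\Gamma_{LL}$ and $V(0,0)=\Gamma_{LR}$. A subscript on $D$ or $Q$ indicates the variable on which it acts.

\emph{Left of both pointers.}\quad By lemma \ref{coords}:
\begin{align*}
G&=1+c\,D_zD_w\bigl((1+tAB)G\bigr)\\
G_1&=1+t\,D_w\bigl((1+B)G_1-(1+tB)G(0,w)\bigr)\\
sG_0&=s+(1+t)G_0-4tG_1(0)+t(1+t)G(0,0)
\end{align*}
Define:
\[
f(w)=c(1+tB)G(0,w)-\tfrac12c(1+t)G(0,0),\qquad a=2cG_1(0)-f(0)
\]
and let $b=sG_0$ and $\Lambda(w)=cBG_1$. The three equations become:
\[
KG=zw-f(z)-f(w),\qquad K(s,w)G_1=sw-a-f(w),\qquad -2tb=s^2-2a
\]
This gives \eqref{ef} and the formulas for $\Lambda$ and $b$.

\emph{Between the pointers.}\quad Let $N=Q_zM$ and $N_1=QM_1$. Then:
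\begin{align*}
M&=D_w\bigl(sx(1+tAB)N+A\Lambda(w)\bigr)\\
sM_1&=sx(1+A)N_1-sx(1+tA)N(z,0)+A\bigl(b-\Lambda(0)\bigr)
\end{align*}
Define $v(w)=wM(0,w)$, $e=sM_1(0)$, and:
\[
(z-x)\,u(z)=c(1+tA)N(z,0)+xA\Lambda(0)
\]
Using the identity $z\,QH=xH+(z-x)H(0)$, we obtain:
\begin{align*}
KN&=xA\Lambda(w)+(z-x)\bigl(v(w)-u(z)\bigr)\\
K(z,s)N_1&=xbA+(z-x)\bigl(e-u(z)\bigr)
\end{align*}
The first equation gives \eqref{eu}. The second is the required formula for $E=s\kappa N_1$.

\emph{Right of both pointers.}\quad We have $V=s(1+tAB)Q_zQ_wV+J$, where:
\[
J=AB\bigl(sxN_1(z)+sxN_1(w)+b\bigr)
\]
Define $\psi(z)=xV(z,0)/(x-z)-\frac12V(0,0)$. The same identity, applied in both variables, gives:
\[
K\,Q_zQ_wV=tJ-(z-x)(w-x)\bigl(\psi(z)+\psi(w)\bigr)
\]
This proves \eqref{epsi}, and $2\psi(0)=V(0,0)$. The vector $(1-T)^{-1}\qq$ satisfies the same equation with $J=1$, which gives $\chi$.
\end{proof}

\section{The Growth Rate}

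It remains to show that the denominators in proposition \ref{formula} contribute no poles.

\begin{lemma}\label{signs}
If $0<x\le2/5$, then $\alpha<0$ and $\beta<0$.
\end{lemma}
\begin{proof}
The Neumann series for $G$ has nonnegative terms, so $2f(\xi)\ge2f(0)\ge c(1+t)$. Since $\Lambda$ is holomorphic at $\xi$, we have $a=s\xi-f(\xi)$. Therefore:
\[
-2t\alpha=s^2-2t^2-2s\xi+2f(\xi)\ge s\sqrt{1-6t+t^2}-t-t^3
\]
The right side decreases with $t$, and at $t=0.16$ it exceeds $0.21-0.165$.

For $\beta$, we use the coordinates $r,k$. The $(r,r)$ component of $(1-T)^{-1}\qq$ is $-1/(2x^3\nu)$. Divide the $(k,r)$ and $(k,k)$ components by this number, and call the results $k_1$ and $k_2$. By lemma \ref{coords} both have nonnegative coefficients, and:
\[
k_1=\sigma_r\,Dk_1+st\nu^2A
\]
Setting $z=\xi'$ gives $k_1(0)=st\nu^2/(1-\xi')$. Hence $2xk_1(0)\le\frac92x^3(1+x)\nu\le0.672$. Since $H(0)=r-xk(0)$, we conclude that:
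\[
-s\Gamma_{RR}=\frac{s\bigl(1-2xk_1(0)+tk_2(0,0)\bigr)}{2x^3\nu}\ge\frac{0.84\cdot0.328}{0.214}>1\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By the lemma and proposition \ref{formula}, the series $W_L$ and $W_R$ continue analytically along $[0,2/5]$. Their coefficients are nonnegative, so by Pringsheim's theorem their radii of convergence exceed $2/5$. Now:
\[
S=\frac{s^2}{t}\,(1-sW_L)(1-sW_R)\,\Gamma_{LR}
\]
By proposition \ref{resolvent}, $S$ is holomorphic on a neighborhood of $|x|\le2/5$, apart from at most a simple pole at $x_*$. Thus $S_n=Cx_*^{-n}+O\bigl((5/2)^n\bigr)$. Guba's lower bound shows that $C\ne0$, so $C>0$.
\end{proof}

\section{The Kernel Curve}

We now begin the proof of theorem \ref{B}. The idea is to carry $S$ around a certain loop in the $x$-plane, and to show that the pole of $\Gamma_{LR}$ at $x_*$ disappears and never returns. This will be incompatible with D-finiteness, since the branches of a D-finite function span a finite-dimensional space.

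Let $\mathcal E\subset\mathbb P^1\times\mathbb P^1$ be the curve $K=0$, that is:
\[
(zw-c)(1-z)(1-w)=tc
\]
Its discriminant with respect to $w$ is $\Delta(z)=(1-z)\Delta_1(z)$, where:
\[
\Delta_1(z)=(z-c)^2(1-z)-4tcz
\]
We have:
\[
\Delta_1(s)=ts^2(1-6t+t^2),\qquad \Delta_1(x)=t(1-x)\bigl((1-x+x^3)^2-4x^3(1+x)\bigr)
\]
Let $x_b=\sqrt2-1$, where $\Delta_1(s)$ has a simple zero. The last factor of $\Delta_1(x)$ decreases on $[0,0.42]$ and is positive at $0.42$, so $\Delta_1(x)>0$ for $0<x\le x_b$. Also, $\Delta_1$ is positive at $0$ and negative at $c$ and $1$. For $0<x<x_b$, its roots therefore satisfy:
\[
0<z_1<c<z_2<x<s<z_3<1
\]
At $x_b$, the point $s$ crosses the simple root $z_3$. At $x=1/2$ there are no roots in $(c,1)$, since $(z-c)(1-z)<4tc$ there. Hence there is a first $x_c\in(x_b,1/2)$ at which $z_2=z_3$, and $z_3<s$ for $x_b<x\le x_c$.

Until further notice, let $0<x\le2/5$. Since $\Delta$ has simple roots, $\mathcal E$ is a smooth curve of genus one. Let $\Omega=2\int_{z_2}^{z_3}dz/\sqrt\Delta$, and let $Z(\omega)$ be the nonconstant solution of:
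\[
(Z')^2=\Omega^2\Delta(Z),\qquad Z(0)=z_2
\]
This is an even elliptic function of order two, with periods $1$ and $\tau\in i\mathbb R_+$. It maps $0$, $1/2$, $(1+\tau)/2$, $\tau/2$ to $z_2,z_3,1,z_1$, and it increases on $[0,1/2]$. Define $0<\mu<\rho<\lambda<1/2$ by:
\[
Z(\mu)=x,\qquad Z(\rho)=3/5,\qquad Z(\lambda)=s
\]

\begin{lemma}\label{unif}
There is a $\theta\in(0,1/2)$ such that $\omega\mapsto\bigl(Z(\omega),Z(\omega-\theta)\bigr)$ uniformizes $\mathcal E$. Furthermore:
\begin{enumerate}
\item Modulo periods, $Z$ has poles at $\frac{1+\tau}2\pm\theta$ and zeros at $\frac{1+\tau}2\pm2\theta$. In particular, $\theta=\Omega^{-1}\int_1^\infty dz/\sqrt\Delta$.
\item The strip $\Sigma=\{|\re\omega|\le\theta/2\}$ contains a zero $\omega_0$ of $Z$, and $|Z|<3/5$ on $\Sigma$.
\item $Z(\lambda-\theta)=\xi$ and $Z(\mu-\theta)=\xi'$, and both $\lambda-\theta$ and $\mu-\theta$ lie in $(-\rho,\rho)$.
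\end{enumerate}
\end{lemma}
\begin{proof}
Observe that the equation:
\[
(|z|^2-c)\,|1-z|^2=tc\tag{$*$}
\]
has no solutions with $|z|\le\sqrt c$, and that its left side exceeds $tc$ when $|z|=3/5$. Its least positive solution $z_d$ therefore lies in $(\sqrt c,3/5)$. Since $(z_d,z_d)\in\mathcal E$, we have $\Delta(z_d)\ge0$, so $z_d\in[z_2,z_3]$.

Identify $\mathcal E$ with the torus so that $z=Z(\omega)$ and $(z_d,z_d)$ corresponds to a point $\theta/2\in[0,1/2]$. The involution exchanging $z$ and $w$ fixes this point, so it is $\omega\mapsto\theta-\omega$. It also fixes $(\theta+1)/2$, so $Z((\theta+1)/2)>z_d$, which forces $\theta<1/2$. Clearly $\theta\ne0$.

The two values of $w$ over $Z(\omega)$ are $Z(\omega\pm\theta)$. Over $z=1$ both are $\infty$, and over $z=\infty$ they are $0$ and $1$. This proves (1). For $0<\omega<1/2$ the smaller value is $Z(\omega-\theta)$, which proves (3).

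On the line $\re\omega=\theta/2$ we have $w=\bar z$, so $(*)$ holds. By connectedness, $\sqrt c<|Z|<3/5$ on this line. If $\Sigma$ contained a pole it would contain both, and the maximum principle on the strip $\theta/2\le\re\omega\le1-\theta/2$ would give $z_3<3/5$. This is false, so $Z$ is holomorphic on $\Sigma$ and $|Z|<3/5$ there. Finally, $|Z(\tau/2)|<\sqrt c$, so the minimum principle gives a zero in $\Sigma$.
\end{proof}

The pole at $x_*$ corresponds to a coincidence on the curve. We need to know that there are no others.

\begin{lemma}\label{arith}
At $x=x_*$, the function $\lambda-\mu-\theta$ has a simple zero, and the numbers $\pm\mu+n\theta+j$ $(n,j\in\mathbb Z)$ are all distinct.
\end{lemma}
\begin{proof}
At $x_*$ the roots of $P$ are $x$ and $2x$, so $\lambda-\theta=\pm\mu$. The sign is $+$ because $\xi'\ne s$. The zero is simple because $P(Z(\mu))=P(x)$ has a simple zero, while $P(Z(\lambda-\theta))$ vanishes identically.

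We claim that neither of the equations:
\[
(z-c)^2(1-z)=4tcz,\qquad (z^2-c)(1-z)^2=tc
\]
has a root in $\mathbb Q(\sqrt5)$. Any root would be an algebraic integer. Here $x$ is a unit and $c=\sqrt5\,x^3$. Modulo the prime $2$ we have $c\equiv1$, so a root of the first equation has $z\equiv1$. Then $8$ divides the left side but not the right. In the second equation, the prime $\sqrt5$ divides the right side exactly once, so it divides $z$. Dividing by $c$ gives $-1\equiv t\pmod{\sqrt5}$, whereas $t\equiv1$. This proves the claim.

Call $\omega$ \emph{rational} if the corresponding point of $\mathcal E$ is defined over $\mathbb Q(\sqrt5)$. Rationality is preserved by $\omega\mapsto-\omega$ and $\omega\mapsto\theta-\omega$, and hence by translation by $\theta$. The points $(1,\infty)$ and $(s,x)$ show that $(1+\tau)/2$ and $\mu$ are rational. By the claim, $0$, $1/2$ and $\tau/2$ are not rational, and neither is any fixed point of $\omega\mapsto\theta-\omega$ on the torus.

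If $2\mu=n\theta+j$, then $j/2$ or $(\theta+j)/2$ is rational, a contradiction. Suppose $\theta=j/n$ in lowest terms. If $n$ is even, then $(1+\tau+n\theta)/2\equiv\tau/2$ is rational. If $n$ is odd, then $(1+\tau+j+\theta)/2$ is rational. Both are contradictions.
\end{proof}

The function $Z$ and the numbers $\tau,\theta,\lambda,\mu$ are given by elliptic integrals. They continue analytically along any path in the $x$-plane on which $\Delta$ has simple roots and $\Delta(s)\Delta(x)\ne0$, and $\im\tau$ remains positive.

\begin{proposition}\label{loop}
There is a loop $\mathcal C$ based at $x_*$, along which $\im(\tau/\theta)>0$, that returns the germs $Z,\tau,\theta,\mu$ to themselves and takes $\lambda$ to $\lambda-n_0$ for some integer $n_0>0$.
\end{proposition}
\begin{proof}
Let $\mathcal C_b$ be the loop that runs along the real axis, circles $x_b$ once, and returns. It fixes $Z,\tau,\theta,\mu$. Since $s-z_3$ has a simple zero at $x_b$, it takes $\lambda$ to $1-\lambda$.

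Let $\mathcal C_c$ be the loop that runs along the real axis, circles $x_c$ \emph{twice}, and returns the same way. It makes small detours above $x_b$ and any zeros of $\Delta_1(x)$. Near $x_c$, the period $\Omega$ is an integral around a fixed contour enclosing $z_2$ and $z_3$. Thus $\Omega$ and $\theta$ are holomorphic and positive at $x_c$. By the classical expansion of the modular lambda function, $e^{\pi i\tau}$ is a holomorphic function of the cross-ratio:
\[
\frac{(z_3-z_2)(1-z_1)}{(z_3-z_1)(1-z_2)}
\]
near $0$, with a simple zero there. Hence it is holomorphic in $\sqrt{x_c-x}$, with a zero of some order $n\ge1$. So $\mathcal C_c$ fixes $Z$ and $\theta$, and takes $\tau$ to $\tau+2n$. For $x_b<x<x_c$ we have:
\[
\lambda=\frac{1\pm\tau}2\mp\frac i\Omega\int_s^1\frac{dz}{\sqrt{-\Delta}}
\]
and the integral is holomorphic at $x_c$. Therefore $\mathcal C_c$ takes $\lambda$ to $\lambda\pm n$.

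The loop $\mathcal C_c\,\mathcal C_b\,\mathcal C_c^{-1}\,\mathcal C_b$ now takes $\lambda$ to $\lambda\pm2n$. It fixes $Z,\tau,\theta,\mu$, because $\mathcal C_b$ fixes every branch of these that occurs. (Each branch of $\mu$ is $\pm\mu$ plus a period.) Let $\mathcal C$ be this loop or its inverse.

At real points of the loop $\theta$ is positive, so $\im(\tau/\theta)>0$ there, and also on sufficiently small detours. On the circles around $x_c$, the arguments of $\theta$ and $\tau$ tend to $0$ and $\pi/2$ as the radius shrinks.
\end{proof}

\section{Analytic Continuation}

Let $x$ be real and slightly less than $x_*$. Composing with $Z$, we regard $f$, $\Lambda$, $u$, $v$, $E$, $\psi$, $\chi$, $\kappa$ and $P$ as even, $\tau$-periodic functions of $\omega$, defined near $\Sigma\cup(-\rho,\rho)$. From now on we write $f(\omega)$ for $f(Z(\omega))$, and so forth. Equations \eqref{ef}--\eqref{echi} relate values at $\omega$ and $\omega-\theta$ near the right edge of $\Sigma$. Together with proposition \ref{kernel}(3), they extend the functions one after another to meromorphic functions on $\mathbb C$. By evenness, the equations also hold with $\omega+\theta$ in place of $\omega-\theta$.

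The functions $\Lambda$ and $E$ are holomorphic at $\lambda-\theta$, where $P$ vanishes. Comparing proposition \ref{kernel}(3) with \eqref{ef} and \eqref{eu}, we find in turn that:
\begin{equation}\label{consts}
a=f(\lambda),\qquad b=\Lambda(\lambda),\qquad e=v(\lambda)
\end{equation}
Let:
\[
\mathcal M=\{\mu\}\cup\{j\pm\mu:j\ge1\},\qquad \mathcal L=\{j\pm\lambda:j\ge1\}
\]
These are the positive solutions of $Z=x$, and the positive solutions of $Z=s$ other than $\lambda$.

\begin{lemma}\label{poles}
For all but countably many such $x$, the real poles of these functions are simple. The function $f$ has none. For the others, they are among the following points and their negatives, where $m\in\mathcal M$, $\ell\in\mathcal L$ and $n\ge0$:
\[
\begin{array}{c|l}
\Lambda&\ell\pm\theta\\
u&m+2n\theta,\quad \ell+2n\theta\\
v&m+(2n+1)\theta,\quad \ell+(2n-1)\theta\\
E&m+2n\theta,\quad \ell+2n\theta,\quad\ell\pm\theta\\
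\psi&m+n\theta,\quad \ell+(n-1)\theta
\end{array}
\]
\end{lemma}
\begin{proof}
By lemma \ref{arith}, the functions $\pm\lambda+n\theta+j$ and $\pm\mu+n\theta+j$ are all distinct. We exclude the $x$ at which two of them agree.

The only possible poles in $(-\rho,\rho)$ are simple poles of $u$, $E$ and $\psi$ at $\pm\mu$. If $\omega\ge\rho$, then $\omega-\theta>-\mu$ by lemma \ref{unif}(3). We can therefore find the positive poles by induction, moving right in steps of $\theta$, without meeting a negative pole. For $f$ there are none, since $Z$ has no real poles.

The zeros of $P$ are simple, and lie at $\pm\lambda\pm\theta+j$. When $j=0$, the right sides in proposition \ref{kernel}(3) vanish as well, by \eqref{ef}, \eqref{eu} and \eqref{consts}. The remaining positive zeros are the points $\ell\pm\theta$. This gives the row for $\Lambda$.

The positive poles of $\kappa$ are the points of $\mathcal M$. The rows for $u$ and $v$ follow by induction from:
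\[
u(\omega)=v(\omega-\theta)+x\kappa(\omega)\Lambda(\omega-\theta),\qquad
v(\omega)=u(\omega-\theta)-x\kappa(\omega-\theta)\Lambda(\omega)
\]
The row for $E$ follows from its formula, and the row for $\psi$ follows from \eqref{epsi}. In each product that occurs, the two factors have no real pole in common, so the poles are simple.
\end{proof}

Now fix $k\in\mathbb Z$, and let $\mathcal X$ be a simply connected Riemann surface made from a chain of small discs along $\mathcal C^k$. Then $x,\tau,\theta,\lambda,\mu,\omega_0$ are holomorphic functions on $\mathcal X$. Fix a real point $\bar x<x_*$ in the first disc.

\begin{definition}
A meromorphic function on $\mathcal X\times\mathbb C$ is \emph{tame} if it is $\tau$-periodic in $\omega$, and there is a constant $n_*$ such that each component of its polar set is either a fiber $\{\text{point}\}\times\mathbb C$ or a graph:
\[
\omega\equiv\gamma+n\theta+j\pmod\tau,\qquad \gamma\in\{\pm\lambda,\ \pm\mu,\ (1+\tau)/2\}
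\]
where the integers $n,j$ are both at least $-n_*$ or both at most $n_*$. We call the latter components \emph{polar graphs}.
\end{definition}

Tame functions are closed under sums, products, and the substitutions $\omega\mapsto-\omega$ and $\omega\mapsto\omega\pm\theta$. The functions $Z$, $1/(Z-x)$, $\kappa$ and $1/P$ are tame.

\begin{lemma}\label{split}
Let $h$ be tame. Let $u_1,u_2$ be even, $\tau$-periodic, and holomorphic near $\{\bar x\}\times\Sigma$, and suppose that $u_1(\omega)+u_2(\omega-\theta)=h(\omega)$ near the right edge of $\Sigma$. Then $u_1+\varepsilon$ and $u_2-\varepsilon$ extend to tame functions, for some function $\varepsilon$ of $x$ alone.
\end{lemma}
\begin{proof}
Call a polar graph of $h$ \emph{left} or \emph{right} according to its side of the line $\re\omega=\theta/2$ at $\bar x$. Let $\zeta=e^{2\pi i\omega/\tau}$. Since $\im\tau>0$ and $\im(\tau/\theta)>0$, adding $1$ or $\theta$ to $\omega$ multiplies $|\zeta|$ by a factor greater than one. Thus, over any compact subset of $\mathcal X$, the right graphs tend to $\zeta=\infty$ and the left graphs tend to $\zeta=0$.

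Working locally on $\mathcal X$, subtract from $h$ its principal parts in $\zeta$ along the finitely many right graphs that meet $|\zeta|\le2$ and left graphs that meet $|\zeta|\ge1/2$. Their coefficients are meromorphic in $x$. Split the Laurent series of the remainder on $|\zeta|=1$, and restore the principal parts. We obtain:
\[
h=h_0+h_++h_-
\]
where $h_0$ depends only on $x$, the function $h_+$ has only right polar graphs and vanishes at $\zeta=0$, and $h_-$ has only left polar graphs and vanishes at $\zeta=\infty$. This decomposition is unique by Liouville's theorem, so it is defined over all of $\mathcal X$.

Write $h_\pm[\eta]=h_\pm(\eta+\omega)+h_\pm(\eta-\omega)$, and let:
\begin{align*}
\tilde u_1(\omega)&=\sum_{n\ge0}\Bigl(h_+[-2n\theta]-h_-[(2n+2)\theta]\Bigr)\\
\tilde u_2(\omega)&=h_0+\sum_{n\ge0}\Bigl(h_-[(2n+1)\theta]-h_+[-(2n+1)\theta]\Bigr)
\end{align*}
After clearing poles along fibers, the tails converge geometrically on compact sets. These functions are tame and even, and are holomorphic near $\{\bar x\}\times\Sigma$. The sum $\tilde u_1(\omega)+\tilde u_2(\omega-\theta)$ telescopes to $h(\omega)$.

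The differences $\tilde u_i-u_i$ therefore satisfy the equation with $h=0$. For real $x$ near $\bar x$, this extends them to entire functions with periods $2\theta$ and $\tau$. So they are opposite constants.
\end{proof}

\begin{proposition}\label{tame}
The functions $f,\Lambda,u,v,E,\psi,\chi$ extend to tame functions. The germs of $f$ and $\chi$ are the same at both ends of $\mathcal C^k$. The series $S$ continues meromorphically along $\mathcal C^k$, as:
\begin{equation}\label{Scont}
S=\frac{2s^2\,\psi(\omega_0)}{\alpha\beta},\qquad \alpha=t+\frac{2f(\lambda)-s^2}{2t},\qquad\beta=1+2s\chi(\omega_0)
\end{equation}
\end{proposition}
\begin{proof}
We treat the functions in the order listed, using lemma \ref{split} and proposition \ref{kernel}(3). For $f$, $\psi$ and $\chi$ we have $u_1=u_2=(\tilde u_1+\tilde u_2)/2$. For the pair $(u,-v)$, the condition $v(\omega_0)=0$ shows that $\varepsilon$ is meromorphic on $\mathcal X$. The constants $a,b,e$ are meromorphic on $\mathcal X$ by \eqref{consts}, since $\omega=\lambda$ is not a polar graph by lemma \ref{poles}.

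Before applying the lemma to $u$, $\psi$ or $\chi$, we subtract a multiple of $1/(Z-x)$ to remove the poles at $\pm\mu$. Since $\xi'\ne x$, the required coefficient is the value at $\omega=\mu$ of $Z-x$ times the right side of the equation. This is meromorphic on $\mathcal X$.

The equations for $f$ and $\chi$ do not involve $\lambda$. By proposition \ref{loop}, their right sides and each of their polar graphs return to themselves along $\mathcal C^k$. So do $h_0$ and $h_\pm$, and hence so do $f$ and $\chi$. Finally, \eqref{Scont} follows from propositions \ref{formula} and \ref{kernel}.
\end{proof}

\section{The Growth Series is not D-finite}

\begin{proposition}\label{nopole}
For every $k\ge1$, the continuation of $\Gamma_{LR}=2\psi(\omega_0)$ along $\mathcal C^k$ is holomorphic at $x_*$.
\end{proposition}

In proving this, we work at the far end of $\mathcal C^k$. There $x=x_*$, the numbers $\tau,\theta,\mu$ have their original values, and:
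\[
\lambda=\mu+\theta-N,\qquad\text{where }N=kn_0>0
\]
Whether a graph is polar, and to what order, can be decided near $\bar x$. So lemma \ref{poles} still lists the possible real polar graphs, with $\mathcal L=\{j\pm\lambda:j\ge1\}$ computed from the new $\lambda$. The non-real graphs are back in their original positions, so none of the polar ones meets $\Sigma$. In particular, no polar graph passes through $\omega_0$.

\begin{terminology}
A tame function is \emph{finite} if it has no pole along the fiber at the far end. If it has a pole of order $p\ge1$ there, its \emph{leading coefficient} is the restriction to the fiber of $(x-x_*)^p$ times the function. This is a nonzero meromorphic function of $\omega$, and is holomorphic off the polar graphs.
\end{terminology}

\begin{lemma}
The functions $f,\Lambda,u,v,E$ are finite, and $a,b,e$ are holomorphic at the far end.
\end{lemma}
\begin{proof}
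The germ of $f$ is unchanged and has no real polar graphs. This takes care of $f$, $a$, $b$ and $\Lambda$.

Suppose $u$ or $v$ is not finite. By \eqref{eu} they have poles of the same order, with leading coefficients satisfying $u_0(\omega)=v_0(\omega\pm\theta)$. Thus $u_0$ has periods $2\theta$ and $\tau$. It has no poles off $\mathbb R+\tau\mathbb Z$, since a translate of such a pole would be a pole of $u_0$ or $v_0$ in $\Sigma$.

The real polar graphs of $u$ lie in one-sided progressions with difference $\pm2\theta$. These start at distinct points of the form $\pm\mu+j$ or $\pm(\mu+\theta)+j$, no two of which are congruent modulo $2\theta$ by lemma \ref{arith}. So every real coset of $2\theta\mathbb Z$ contains a point on no polar graph. Hence $u_0$ is entire, and therefore constant. But $v(\omega_0)=0$, so this constant is zero, a contradiction.

Finally, consider $e=v(\lambda)$. The coset $\lambda+\theta\mathbb Z$ contains no point of $\pm\mathcal L$, and its only point of $\pm\mathcal M$ is $\mu-N\in-\mathcal M$. The polar graphs of $v$ on this coset thus lie at $\mu-N-(2n+1)\theta$ with $n\ge0$, and they miss $\lambda$. Hence $e$ is holomorphic, and $E$ is finite.
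\end{proof}

\begin{proof}[Proof of Proposition \ref{nopole}]
It suffices to show that $\psi$ is finite. If not, then by \eqref{epsi} and the lemma its leading coefficient satisfies $\psi_0(\omega+\theta)=-\psi_0(\omega)$. We will show that $\psi_0$ is holomorphic at some point of each coset of $\theta\mathbb Z$. It is then entire and elliptic, hence constant, hence zero, a contradiction.

The non-real cosets meet $\Sigma$, and are handled as before. A real coset that meets a polar graph contains exactly one solution of $Z=x$ and one solution of $Z=s$. By evenness, we may assume that the first is some $m\in\mathcal M$. Unless the second lies in $-\mathcal L$, the polar graphs on this coset are bounded below and we are done. If $m=\mu+j$, the second solution is $\lambda+N+j\in\mathcal L$. So the only case left is:
\[
m=j-\mu,\qquad m-\theta=-\ell,\qquad \ell=\lambda+N-j\in\mathcal L
\]
Here the progressions $m+n\theta$ and $\theta-\ell-n\theta$ cover the whole coset, and they overlap at $m$.

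By lemma \ref{arith}, the functions $y_1=\omega-m$ and $y_2=\omega+\ell-\theta$ are local coordinates on $\mathcal X\times\mathbb C$ at the point $(x_*,m)$. Let $\mathcal O$ be the ring of holomorphic germs at this point. We use a subscript $\pm$ for evaluation at $\omega\pm\theta$. By lemmas \ref{arith} and \ref{poles}:
\[
\kappa_\pm,\ \Lambda_-,\ v_-,\ u_+,\ 1/P_\pm\in\mathcal O,\qquad \kappa\in y_1^{-1}\mathcal O,\qquad 1/P\in y_2^{-1}\mathcal O
\]
Equations \eqref{epsi} and \eqref{eu} give:
\begin{gather*}
\psi_--\psi_+=t(\kappa_--\kappa_+)(xE+b\kappa)+tx\kappa\,(E_--E_+)\\
u=v_-+x\kappa\Lambda_-,\qquad u_-=u_++x(\kappa_--\kappa_+)\Lambda
\end{gather*}
Substitute the last two equations into $E=(xb\kappa+e-u)/P$ and its shift $E_-$. Modulo $y_1^{-1}\mathcal O+y_2^{-1}\mathcal O$, we obtain:
\[
\psi_--\psi_+\equiv \frac{tx^2\kappa\,(\kappa_--\kappa_+)}{P\,P_-}\,\bigl(bP_--\Lambda_-P_--\Lambda P\bigr)
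\]
At our point $Z=x$ and $Z_-=s$. By proposition \ref{kernel}, the last factor is holomorphic, with value:
\[
t(s^2-2a)-t(s^2-a-f_-)-t(sx-a-f)=t\,(f+f_--sx)
\]
This is zero by \eqref{ef}. The factor therefore lies in $y_1\mathcal O+y_2\mathcal O$, and so:
\[
\psi_++\frac{H_1}{y_1}=\psi_--\frac{H_2}{y_2}\qquad\text{for some }H_1,H_2\in\mathcal O
\]
By lemma \ref{poles}, the only possible polar graph of the left side near our point is $y_1=0$, and the only one for the right side is $y_2=0$. So neither side has any. The leading coefficient of the left side is $\psi_0(\omega+\theta)$, and we conclude that $\psi_0$ is holomorphic at $m+\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $S^{[k]}$ be the meromorphic germ at $x_*$ obtained by continuing $S$ along $\mathcal C^k$. Call $k$ \emph{singular} if $S^{[k]}$ has a pole at $x_*$. By theorem \ref{A}, $0$ is singular.

For the rest of the proof, $f$, $\lambda$ and $\theta$ have their original values at $x_*$. The germ of $\beta$ is the same for every $k$, and $\beta(x_*)\ne0$. By \eqref{Scont} and proposition \ref{nopole}, every singular $k\ge1$ satisfies:
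\begin{equation}\label{bad}
f(\lambda-kn_0)=\tfrac12s^2-t^2
\end{equation}
Note that \eqref{bad} fails for $k=0$, by lemma \ref{signs}.

Suppose now that $S$ satisfies a linear differential equation of order $d$ with polynomial coefficients. Every $S^{[k]}$ satisfies the same equation. Hence, for each $q\ge1$, the germs $S^{[0]},S^{[q]},\ldots,S^{[dq]}$ are linearly dependent. Continuing this dependence along powers of $\mathcal C^q$ gives a linear recurrence with constant coefficients for the two-sided sequence $S^{[jq]}$. It follows that $S^{[0]}$ is a linear combination of any $d$ consecutive terms. Therefore, \emph{among any $d$ consecutive multiples of $q$, one is singular}.

Taking $q=1$, we find a $p\ge1$ such that $k$ and $k+p$ are both singular for infinitely many $k\ge1$. The function:
\[
f(\omega-pn_0)-f(\omega)
\]
then vanishes at infinitely many points $\lambda-kn_0$. These points are distinct modulo $2\theta$, since $\theta$ is irrational by lemma \ref{arith}. The function is real-analytic, and by \eqref{ef} it has period $2\theta$. So it vanishes identically.

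But then \eqref{bad} fails for every multiple $k$ of $p$, so no positive multiple of $p$ is singular. Taking $q=p$ gives a contradiction.
\end{proof}

\section{Consequences}

The question in \cite{Belk} is phrased in terms of balls rather than spheres.

\begin{corollary}
Let $\gamma(n)$ be the number of elements of $F$ of length at most $n$. Then $\gamma(n+1)/\gamma(n)\to(3+\sqrt5)/2$, and the series $\sum\gamma(n)x^n$ is not rational, algebraic, or D-finite.
\end{corollary}
\begin{proof}
The limit follows from theorem \ref{A}. The series is $S(x)/(1-x)$, and multiplication by $1-x$ preserves D-finiteness.
\end{proof}

S.~Cleary, M.~Elder and J.~Taback \cite{CET} showed that no regular language of $\{x_0,x_1\}$-geodesics represents every element of $F$. For languages with unique representatives, we can exclude a larger class:

\begin{corollary}
No unambiguous context-free language consists of exactly one $\{x_0,x_1\}$-geodesic word for each element of $F$.
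\end{corollary}
\begin{proof}
Such a language would have generating function $S(x)$. By the Chomsky--Sch\"utzenberger theorem (see \cite{FlSe}), the generating function of an unambiguous context-free language is algebraic.
\end{proof}

\end{document}
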